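\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

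\begin{document}

\title[Smoothly trivial symplectomorphisms]{Smoothly trivial symplectomorphisms and\\ curves of zero area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the kernel of the map from the symplectic to the smooth mapping class group contains a free abelian group of infinite rank, for every closed simply-connected symplectic 8-manifold with a non-torsion class of zero area and zero Chern number. This includes all monotone Fano fourfolds of Picard rank at least two, and all polarised simply-connected projective fourfolds with $b_2\ge 3$. The result holds in every dimension $2n\ge 6$ under a coprimality condition on $c_1$.

The main tool is a finiteness theorem for the fibrewise Gromov--Witten invariants of Hamiltonian fibrations over the sphere. To prove it, we attach a shift operator to an arbitrary Hamiltonian loop.
\end{abstract}

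\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
Throughout the paper, $(X,\omega)$ is a closed simply-connected symplectic manifold, of dimension $2n\ge 6$ unless we say otherwise. We study the group
$$
K(X,\omega)=\ker\big(\pi_0\Symp(X,\omega)\longrightarrow\pi_0\Diff(X)\big).
$$
Seidel showed that in dimension four this group can be non-trivial \cite{SeTh} and even infinite \cite{Se00}, using Dehn twists around Lagrangian spheres. Tonkonog \cite{To} proved that it is infinite for most hypersurfaces of even complex dimension in Grassmannians, again using Dehn twists. Sheridan and Smith \cite{ShSm}, and then Smirnov \cite{Sm22}, found K3 surfaces for which it is infinitely generated.

These results depend on special geometry: a supply of Lagrangian spheres, or a moduli space of complex structures with large fundamental group. We show that in higher dimensions no such geometry is needed. A condition on the two classes $[\omega]$ and $c_1(X)$ already forces $K(X,\omega)$ to be large. Let
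$$
H_2^\omega=\{A\in H_2(X;\Z):\ \omega(A)=0\},
$$
and define the integer $N\ge0$ by $c_1(H_2^\omega)=N\Z$.

\begin{theorem}\label{th:main}
Suppose there is a non-torsion class $B\in H_2(X;\Z)$ with $\omega(B)=c_1(B)=0$, and that $\gcd(N,n-3)=1$. Then $K(X,\omega)$ contains a free abelian group of infinite rank.
\end{theorem}

We use the convention $\gcd(m,0)=m$. There is no monotonicity, semipositivity or K\"ahler assumption. The generators are new twists, each supported in a neighbourhood of a surface of zero area.

\subsection{Manifolds to which the theorem applies}
When $n=4$, the coprimality condition is automatic.

\begin{corollary}\label{cor:eight}
Let $\dim X=8$ and let $[\omega]$ be rational. Suppose that $b_2(X)\ge3$, or that $b_2(X)=2$ and $c_1(X)$ is a real multiple of $[\omega]$. Then $K(X,\omega)$ contains a free abelian group of infinite rank.
\end{corollary}

This applies to every Fano fourfold of Picard rank at least two with its monotone form. It also applies to every polarised simply-connected Calabi--Yau fourfold with $b_2\ge2$, and to every smooth ample divisor in a polarised simply-connected fivefold with $b_2\ge 3$. Among the examples are $\P^1\times\P^3$, $\P^2\times\P^2$ and $(\P^1)^4$, whose complex structures are rigid.

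In other dimensions the conclusion holds for a dense set of forms. Let $N_0\ge 0$ be the divisibility of $c_1(X)$ in $H^2(X;\Z)$.

\begin{corollary}\label{cor:dense}
Suppose $b_2(X)\ge3$ and $\gcd(N_0,n-3)=1$; for example, $c_1(X)$ may be any primitive class. Then there are symplectic forms $\omega'$ arbitrarily $C^\infty$-close to $\omega$ such that $K(X,\omega')$ contains a free abelian group of infinite rank.
\end{corollary}

\begin{remark}
Theorem~\ref{th:main} says nothing when $b_2(X)=1$, so it does not contain the results of \cite{To} on Grassmannians. We also make no claim about finite generation of the whole group $K(X,\omega)$.
\end{remark}

\subsection{A finiteness theorem for Hamiltonian fibrations}
Let $E\to S^2$ be a symplectic fibration with fibre $(X,\omega)$. A class of index $-2$ has no holomorphic representative in a generic fibre, but it can have representatives in finitely many fibres. We count such curves together with a map to $\P^1$.

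Fix $d\ge1$. For a non-torsion class $B\in H_2(X;\Z)$ and $b\ge0$, let $n_E(B,b)$ be the virtual number of holomorphic curves of class $B$ in the fibres of $E$, equipped with a degree $d$ map to $\P^1$ having $b$ simple branch points. For $d=1$ and $b=0$, this is the usual count of spheres in the family. Formally, $n_E(B,b)$ is a genus zero invariant of the fibrewise symmetric power of $E$; see Definition~\ref{def:n}. Let $h$ be the dimension of the even Chen--Ruan cohomology of the orbifold $[X^d/S_d]$.

\begin{theorem}[Finiteness]\label{th:finite}
As $E$ ranges over all symplectic fibrations over $S^2$ with fibre $(X,\omega)$, the functions $n_E$ span a vector space of dimension at most $(b_2(X)+3)h^2$.
\end{theorem}

Nothing is assumed about $\pi_1\Symp(X)$ or the quantum cohomology of $X$. It will be important that the bound is independent of $\omega$.

\subsection{Outline of proof of Theorem~\ref{th:finite}}
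The curves in the fibres of $E$ define a first order deformation $\theta$ of the quantum connection of $[X^d/S_d]$. We trivialise $\theta$ twice. Solving in powers of the Novikov variables gives a gauge transformation which is a series in $z^{-1}$, where $z$ is the loop parameter. A shift operator gives another one, which is a series in $z$ with at most a simple pole. The obstructions to making the two agree are solutions of linear differential equations of bounded rank. When the two do agree, the invariants $n_E$ vanish.

Shift operators are normally defined for Hamiltonian circle actions, using equivariant Gromov--Witten theory \cite{OP,Ir17}. An arbitrary loop has no such theory. We find that the ordinary quantum connection of the total space is a substitute: if $Q$ records the degree over $S^2$ and $P$ is the connection in the direction of $Q$, then $Q^{-1}P^2$ is a shift operator, and $P$ plays the role of the equivariant parameter.

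\subsection{Outline of proof of Theorem~\ref{th:main}}
Take a class $A$ of zero area with
\begin{equation}\label{eq:index}
c_1(A)=(n-3)(g-1)-1,
\end{equation}
so that genus $g$ curves in class $A$ have index $-2$. We construct a disc of closed 2-forms on $X$, all cohomologous to $\omega$. They are symplectic except for the central one, which degenerates along a single curve of genus $g$ in class $A$. Moser's argument along the boundary circle produces a smoothly trivial symplectomorphism $f_A$.

Under the hypotheses of Theorem~\ref{th:main}, we can do this for infinitely many classes $A_i$ with the same even $g$. A relation $\prod f_{A_i}^{m_i}=1$ allows us to close up the discs to a family over $S^2$. After a small change of the cohomology class, this is a symplectic fibration $E$ for which $n_E(A_i,3g)$ is a fixed non-zero multiple of $m_i$. By Theorem~\ref{th:finite}, the relations form a group of finite rank.

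\subsection{Related constructions}
The idea of linking a wall of index $-2$ curves by a loop of symplectic forms comes from dimension four. It appears in the work of Kronheimer \cite{Kr} and in Seidel's description of the squared Dehn twist \cite{Se08}. The closest precedent for our $f_A$ is the elliptic twist of Shevchishin and Smirnov \cite{SvSm}; see also \cite{Sm23}. Gromov--Witten invariants of families were applied to symplectomorphism groups by L\^e and Ono \cite{LO} and Bu\c{s}e \cite{Bu}.

We use Seidel's invertible element \cite{Se97,LMP} and McDuff's study of fibrations over $S^2$ \cite{McD}. The passage from higher genus curves to symmetric powers follows Costello \cite{Co}. Our construction of the shift operator was suggested by Iritani's Fourier transform between equivariant quantum cohomology and that of a quotient \cite{Ir25}. The local model uses coupling forms \cite{We,GLS}, for connections of the shape familiar from Hitchin's description of flat $SL_2(\R)$-bundles \cite{Hi}.

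\section{The finiteness theorem}\label{sec:finite}

\subsection{Symmetric powers of a fibration}
A \emph{fibration} will mean a smooth bundle $E\to S^2$ with a smooth family of symplectic forms on its fibres, in a locally constant cohomology class, together with an identification of one fibre with $(X,\omega)$. Since $X$ is simply-connected, $E$ is Hamiltonian and has a section $\mathsf s$. Let $E^{(d)}$ be the $d$-fold fibre product, and put
$$
\cE=[E^{(d)}/S_d],\qquad Y=[X^d/S_d].
$$
These are closed symplectic orbifolds. Any family $J_y$ of tame almost complex structures on the fibres of $E$ extends to a tame structure on $\cE$ for which $\cE\to S^2$ is holomorphic.

We use the genus zero Gromov--Witten invariants of Chen and Ruan \cite[Proposition~3.4.1, Theorems~3.4.2 and~3.4.3]{CR}. They are defined for any closed symplectic orbifold with a tame almost complex structure, and are deformation invariant. They satisfy the dimension, unit and splitting axioms, and the divisor axiom for untwisted classes. For a finite regular moduli space, they are signed counts weighted by automorphisms.

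A genus zero orbifold stable map to $\cE$ amounts to the following data (compare \cite{Co}):
\begin{itemize}
\item a marked nodal rational curve $T$;
\item an admissible cover $\Sigma\to T$ of degree $d$, possibly disconnected, and branched only at marked points and nodes;
\item a holomorphic map $\Sigma\to E$ whose projection to $S^2$ factors through $T$.
\end{itemize}
Let $\Gamma=H_2(X;\Z)/\text{torsion}$. We say the map has class $(B,k)\in\Gamma\times\Z_{\ge0}$ if $\Sigma$ represents $B+kd[\mathsf s]$ modulo torsion. If $k=0$, the image lies in one fibre.

Let $\delta$ be the unit class of the twisted sector of a transposition, whose age is $n/2$. Inserting $\delta$ imposes simple branching at a marked point. If $d=1$, put $\delta=0$.

\begin{definition}\label{def:n}
For $B\in\Gamma\setminus\{0\}$ and $b\ge0$, let $n_E(B,b)=\langle\delta,\dots,\delta\rangle^{\cE}_{(B,0)}$, with $b$ insertions.
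\end{definition}

\subsection{The quantum connection}
Theorem~\ref{th:finite} concerns finitely many fibrations at a time. By deformation invariance, we may therefore perturb $\omega$ and assume it is injective on $\Gamma$. Choose $\epsilon>0$ so that $e(B,b)=\omega(B)+\epsilon b$ is injective on $\Gamma\times\Z$. Let $\Lambda$ be the Novikov field of complex series $\sum c_{B,b}q^Bt^b$ having finitely many terms with $e(B,b)$ below any given bound.

Each element $a=(a',a'')$ of $\mathfrak a=\mathrm{Hom}(\Gamma\times\Z,\C)=H^2(X;\C)\oplus\C$ gives a derivation $\bd_a$ of $\Lambda$, which multiplies $q^Bt^b$ by $a(B,b)$. Two elements of $\mathfrak a$ are distinguished: $e$, and
$$
\deg(B,b)=c_1(B)+(1-n/2)b.
$$
The derivations extend uniquely to the algebraic closure $\bar\Lambda$. The kernel of $\bd_e$ is $\C$, both in $\Lambda$ and in $\bar\Lambda$.

Let $H$ and $H_\cE$ be the even Chen--Ruan cohomologies of $Y$ and $\cE$ over $\C$. Parity refers to the ordinary degree on the inertia orbifold. Let $\mu$ be the operator of multiplication by half the Chen--Ruan degree. Let $p\in H_\cE$ be the pullback of the positive generator of $H^2(S^2)$. For $a\in\mathfrak a$, extend $a'$ to the class $a'_E\in H^2(E;\C)$ vanishing on $\mathsf s$, and put
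$$
\hat a=\sum_{i=1}^d\mathrm{pr}_i^*a'_E+a''\,t\,\delta.
$$
Define a product on $H_\cE\otimes\Lambda[[Q]]$ by
$$
(x*y,w)=\sum_{B,k,b}\frac{q^BQ^kt^b}{b!}\,\langle x,y,w,\delta,\dots,\delta\rangle^\cE_{(B,k)},
$$
where $(\cdot,\cdot)$ is the orbifold Poincar\'e pairing. On $\cH=H_\cE\otimes\bar\Lambda[[Q,z]]$ consider the operators
$$
\nabla_a=z\bd_a+\hat a*{},\qquad P=zQ\bd_Q+p*{},\qquad G=z\bd_z+\kappa Q\bd_Q+\bd_{\deg}+\mu.
$$
Here $\kappa$ is the Chern number of $\cE$ on the class $(0,1)$. Associativity, the divisor axiom and the dimension axiom give
\begin{equation}\label{eq:flat}
[\nabla_a,\nabla_{\tilde a}]=[\nabla_a,P]=0,\qquad [G,\nabla_a]=\nabla_a,\qquad [G,P]=P
\end{equation}
for all $a,\tilde a\in\mathfrak a$. The orbifold $Y$ has analogous operators $\nabla_a=z\bd_a+C_a$ and $G=z\bd_z+\bd_{\deg}+\mu$ on $H\otimes\bar\Lambda[[z]]$. Here $C_a$ is quantum multiplication by $\hat a|_Y$. These operators do not depend on $E$.

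\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item Restriction $H_\cE\to H$ is onto. For any linear section $x\mapsto\tilde x$, we have $H_\cE=\tilde H\oplus p\tilde H$.
\item Modulo $Q$, the operator $p*{}$ is the cup product with $p$. The product induced on the quotient by $Q$ and $p$ is that of $Y$.
\item We have $p*p=Q\hat S$, where $\hat S$ is invertible in $H_\cE\otimes\Lambda[[Q]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rational cohomology of a Hamiltonian fibration over $S^2$ splits additively \cite[Theorem~1.1]{McD}. Every sector of $\cE$ is a finite quotient of some $E^{(j)}$, so (1) follows.

The first claim in (2) is the divisor axiom. For the second, the moduli space of curves with $k=0$ maps to $S^2$, and inserting $p\tilde x$ cuts it down to the moduli space of curves in one fibre. This is the argument of \cite[Proposition~1.6(ii)]{McD}.

By (2), $p*p$ is divisible by $Q$. Let $S$ be the reduction of $\hat S$ modulo $Q$ and $p$. It suffices to show that multiplication by $S$ has non-zero determinant, and for this we may set $t=0$. Then $S$ counts curves with $k=1$ and at most one twisted marked point. A rational curve has no cover branched over just one marked point, so these curves are untwisted. They are the holomorphic sections of $E^{(d)}\to S^2$. Thus $S|_{t=0}$ is the Seidel element of $E^{(d)}$, which is invertible in the quantum cohomology of $X^d$ \cite[Theorem~1.5 and Section~1.3]{McD}. Its inverse is also $S_d$-invariant. At $t=0$, the invariant part is a unital subring of the quantum cohomology of $Y$.
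\end{proof}

Choose the section $x\mapsto\tilde x$ to be graded, with $\tilde 1=1$ and $\tilde\delta=\delta$, and so that $\hat a$ is the lift of $\hat a|_Y$ for all $a$. By Lemma~\ref{lem:standard}(2), there are elements $\theta_a\in\End H\otimes\Lambda$, linear in $a$, such that
\begin{equation}\label{eq:theta}
\nabla_a\tilde x\equiv\widetilde{\nabla_ax}+p\,\widetilde{\theta_ax}\pmod Q.
\end{equation}
For an endomorphism-valued series $w$, write $\nabla_aw=z\bd_aw+[C_a,w]$ and $Gw=[G,w]$. From \eqref{eq:flat} and the unit axiom we obtain
\begin{equation}\label{eq:cocycle}
\nabla_a\theta_{\tilde a}=\nabla_{\tilde a}\theta_a,\qquad G\theta_a=0,\qquad\theta_a(1)=0.
\end{equation}
All non-constant monomials occurring in $C_a$ and $\theta_a$ have $e>0$. The constant term of $\theta_a$ depends only on $a'$.

\subsection{The shift operator}
Let $\cF$ be the $\bar\Lambda$-span of those $\Pi\in\End H\otimes\bar\Lambda[[z]]$ which satisfy $G\Pi=0$ and $\nabla_a\Pi=0$ for all $a$. This space is independent of $E$.

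\begin{proposition}\label{prop:shift}
For every fibration $E$, there is $r\in z^{-1}\End H\otimes\bar\Lambda[[z]]$ such that
\begin{equation}\label{eq:r}
\nabla_ar-\theta_a\in\cF\quad\text{for all }a,\qquad (G+1)r\in z^{-1}\cF.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the operator $\bS$.} The operator $P$ acts on $\cH/Q\cH$ as the cup product with $p$. Hence $P^2\cH\subset Q\cH$, and
$$
\bS=Q^{-1}P^2
$$
is a well-defined $\bar\Lambda[[z]]$-linear operator on $\cH$. From $PQ=Q(P+z)$ and \eqref{eq:flat} we get
\begin{equation}\label{eq:S}
[P,\bS]=-z\bS,\qquad[\nabla_a,\bS]=0,\qquad[G,\bS]=(2-\kappa)\bS.
\end{equation}
For $j\ge1$ we have
$$
\bS(Q^jx)=Q^j\bS x+zQ^{j-1}(2jPx+j^2zx).
$$
So $\bS$ preserves the submodules $(Q,z)^j\cH$, as do $P$, $\nabla_a$ and $G$.

Modulo $z$, the operator $\bS$ is multiplication by $\hat S$. Therefore its eigenvalues on each finite-dimensional space $\cH/(Q,z)^j\cH$ are the eigenvalues of $\hat S*{}$ modulo $Q$. By Lemma~\ref{lem:standard}(3) they are non-zero. In particular $\bS$ is bijective, and
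\begin{equation}\label{eq:quot}
P^2\cH=Q\cH,\qquad\cH/P\cH=H\otimes\bar\Lambda[[z]].
\end{equation}

\emph{Step 2: its logarithm.} The generalised eigenspaces of $\bS$ in the finite-dimensional quotients give a finite decomposition $\cH=\bigoplus_s\cH_s$, with projectors $\Pi_s$. Define $\cL=\log(s^{-1}\bS)$ on $\cH_s$. The series for the logarithm terminates in each quotient.

Let $O$ be one of $P$, $\nabla_a$, $G$, and put $U=s^{-1}\bS$. By \eqref{eq:S}, $[O,U]=cU$, where the scalar $c$ is respectively
$$
-z,\qquad -z\,\bd_as/s,\qquad 2-\kappa-\bd_{\deg}s/s.
$$
Since $c$ commutes with $U$, we have $[O,\varphi(U)]=cU\varphi'(U)$ for every polynomial $\varphi$ with rational coefficients. Taking $\varphi=(U-1)^m$ shows that $O$ preserves $\cH_s$. Taking truncations of the logarithm shows that $[O,\cL]=c$ on $\cH_s$.

In particular, the $\Pi_s$ commute with $P$, $\nabla_a$ and $G$. They descend to $\cH/P\cH$, where they define elements of $\cF$.

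\emph{Step 3: reduction.} We have $\cL P=P\cL+z$, so $\cL$ maps $P^2\cH$ into $P\cH$. By \eqref{eq:quot}, it induces a map $\cH/Q\cH\to H\otimes\bar\Lambda[[z]]$. Since $p\tilde y\equiv P\tilde y$ modulo $Q$, this map has the form
$$
\tilde x+p\tilde y\ \longmapsto\ \rho x+zy,\qquad\rho\in\End H\otimes\bar\Lambda[[z]].
$$
Apply the formulas for $[\nabla_a,\cL]$ and $[G,\cL]$ to $\tilde x$, and reduce modulo $P\cH$ using \eqref{eq:theta}. This gives
$$
\nabla_a\rho-z\theta_a=-z\sum_s\frac{\bd_as}{s}\,\Pi_s,\qquad G\rho\in\cF.
$$
Thus $r=\rho/z$ satisfies \eqref{eq:r}.
\end{proof}

\subsection{Proof of the finiteness theorem}
We need the usual Wronskian lemma.

\begin{lemma}\label{lem:wr}
Let $F$ be a field with a derivation $\bd$, and let $\nabla$ be an additive operator on an $F$-vector space satisfying $\nabla(fv)=(\bd f)v+f\nabla v$. Vectors in $\ker\nabla$ which are independent over $\ker\bd$ are independent over $F$.
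\end{lemma}

\begin{proof}
Apply $\nabla$ to a shortest linear relation, normalised so that one coefficient is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Take fibrations $E_1,\dots,E_c$. Each one has data $\theta$, $r$ and $n_E$ as above, and a bilinear form $\beta(x,y)=(\tilde x,\tilde y)$ on $H$. For a vector in $\C^c$, denote by $\theta,r,n,\beta$ the corresponding linear combinations. They still satisfy \eqref{eq:cocycle} and \eqref{eq:r}. We will show that $n=0$ on a subspace of codimension at most $(b_2+3)h^2$.

\emph{Step 1: solving in the Novikov variables.} Impose the vanishing of $\beta$ and of the constant term of $\theta$. This amounts to at most $(b_2+1)h^2$ conditions.

Consider Novikov series with coefficients in $\End H[z,z^{-1}]$, all of whose monomials have $e>0$. On the coefficient of $q^Bt^b$, the leading part of $\nabla_e$ is $z\,e(B,b)$ plus the commutator with the cup product by a divisor class. The commutator is nilpotent, so $\nabla_e$ is bijective on the space of such series. The solution of $\nabla_eu=\theta_e$ has the form
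$$
u=\sum_{j\ge1}u_jz^{-j},\qquad u_j\in\End H\otimes\Lambda.
$$
By \eqref{eq:cocycle}, $\nabla_e$ annihilates both $\nabla_au-\theta_a$ and $(G+1)u$. Therefore
\begin{equation}\label{eq:u}
\nabla_au=\theta_a\quad\text{for all }a,\qquad(G+1)u=0.
\end{equation}

\emph{Step 2: the expansion at $z=\infty$.} The operator
$$
\cD=G+1-z^{-1}\nabla_{\deg}=z\bd_z+1+\ad\mu-z^{-1}\ad C_{\deg}
$$
is $\bar\Lambda$-linear. By \eqref{eq:u}, the class of $u$ in the quotient
$$
\End H\otimes\Lambda((z^{-1}))\,/\,\End H\otimes\Lambda[z,z^{-1}]
$$
is annihilated by $\cD$ and by $z^{-1}\nabla_e$. An element $\sum w_jz^{-j}$ of the kernel of $\cD$ in this quotient satisfies
$$
(1-j+\ad\mu)\,w_j=[C_{\deg},w_{j-1}]\qquad\text{for }j\gg0.
$$
The operator on the left is invertible for large $j$, so the kernel has dimension at most $h^2$ over $\Lambda$. By Lemma~\ref{lem:wr}, the classes of our series $u$ span a complex vector space of dimension at most $h^2$. After imposing at most $h^2$ more conditions, $u$ is a polynomial in $z^{-1}$.

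\emph{Step 3: the expansion at $z=0$.} Now $w=u-r$ belongs to $\End H\otimes\bar\Lambda((z))$. By Lemma~\ref{lem:wr} applied to the derivation $z\bd_z$, the kernel of $\cD$ on this space has dimension at most $h^2$ over $\bar\Lambda$. The subspace $z^{-1}\cF$ lies in that kernel, and is preserved by $z^{-1}\nabla_e$. It follows that the kernel of $\cD$ on the quotient by $z^{-1}\cF$ also has dimension at most $h^2$.

By \eqref{eq:r} and \eqref{eq:u}, the class of $w$ in this quotient is annihilated by $\cD$ and by $z^{-1}\nabla_e$. Using Lemma~\ref{lem:wr} again, at most $h^2$ further conditions ensure that $w\in z^{-1}\cF$. Then $u=r+w$ has at most a simple pole, so $u=u_1/z$.

\emph{Step 4: vanishing.} Equation \eqref{eq:u} now reads
$$
\bd_au_1=\theta_a,\qquad[C_a,u_1]=0.
$$
Since $\theta_e(1)=0$ and $u_1$ has no constant term, $u_1(1)=0$. Take $a=([\omega],0)$ and $x=\hat a|_Y=C_a1$. Then $u_1(x)=C_au_1(1)=0$. The class $x$ is independent of $q$ and $t$, so $\theta_a(x)=0$.

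For a single fibration, \eqref{eq:theta} gives
$$
(\hat a*\hat a,\hat a)|_{Q=0}=\beta(C_ax,x)+(\theta_ax,x).
$$
By the divisor axiom, the coefficient of $q^Bt^b$ on the left is $\omega(B)^3n_E(B,b)/b!$ for $B\ne0$. For our linear combination, the right-hand side vanishes. As $\omega$ is injective on $\Gamma$, we conclude that $n=0$.
\end{proof}

\section{The local model}\label{sec:local}

Fix $n\ge3$ and an even number $g\ge0$, with $g=0$ if $n=3$. Let $C$ be a Riemann surface of genus $g$, with a conformal metric whose area form $dA$ has total area~$1$.

\subsection{Positive connections}
A Hermitian vector bundle over $C$ has a fibrewise symplectic form $\varpi(\xi,\xi')=\operatorname{Im}(\bar\xi\cdot\xi')$. A real connection $\nabla$ is \emph{symplectic} if it preserves $\varpi$; it need not be unitary. If $F$ is its curvature, define the fibrewise quadratic function $\Theta$ by
$$
\tfrac12\varpi(\xi,F\xi)=\Theta(\xi)\,dA.
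$$

\begin{definition}
A symplectic connection is \emph{positive} if $\Theta(\xi)>0$ for all $\xi\ne0$.
\end{definition}

\begin{lemma}\label{lem:positive}
There are Hermitian line bundles $L_0$ and $L_1$, of degrees $g-2$ and $g-1$, with positive connections. If $g=0$, the connections can be taken unitary. If $g\ge2$, then for any constant $M$, we can arrange that $\Theta(\xi)\ge M|\xi|^2$ on $L_0$.
\end{lemma}

\begin{proof}
Let $L$ be a holomorphic Hermitian line bundle, with Chern connection $\nabla^0$ and Chern form $\gamma$. Let $\mathsf b$ be the conjugate of a holomorphic section of $K_C\otimes L^{-2}$. It is a $\nabla^0$-closed $(0,1)$-form with values in $L^2$. The connection $\nabla\xi=\nabla^0\xi+\mathsf b\bar\xi$ is symplectic, and its curvature is $-2\pi i\gamma+\mathsf b\wedge\bar{\mathsf b}$. In a unitary frame and a local coordinate $x+iy$, write $\mathsf b=f\,(dx-i\,dy)$. Then
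$$
\Theta(\xi)\,dA=\big({-\pi\gamma}+|f|^2\,dx\wedge dy\big)|\xi|^2.
$$
If $g=0$, both degrees are negative, and we take $\mathsf b=0$ and $\gamma<0$.

If $g\ge2$, let $L_1$ be a square root of $K_C$, and let $L_0=L_1(-x_0)$ for a point $x_0\in C$. For $L_1$, take $\mathsf b$ nowhere zero and multiply it by a large constant. For $L_0$, there is a $\mathsf b$ which vanishes only at $x_0$. Choose a metric with $-\pi\gamma>M\,dA$ near $x_0$, and again multiply $\mathsf b$ by a large constant.
\end{proof}

Let $\pi\colon V\to C$ be the bundle $L_0\oplus L_1^{\oplus(n-2)}$, with the direct sum connection. Write its points as $\xi=(\xi_0,\xi')$. The total space has real dimension $2n$, and
\begin{equation}\label{eq:c1V}
c_1(TV)[C]=(n-3)(g-1)-1.
\end{equation}
Let $D=\nabla^{0,1}$, a real Cauchy--Riemann operator on $V$. For a $V$-valued $(0,1)$-form $\eta$, we have $-\frac12\varpi(\eta\wedge\eta)=|\eta|^2dA$, where $|\eta|$ is the length of $\eta$ evaluated on a unit vector. Put $\|\eta\|^2=\int|\eta|^2dA$, and
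$$
\cK=\{\eta\in\Omega^{0,1}(C;V):\ d_\nabla\eta=0\}.
$$

\begin{lemma}\label{lem:coker}
The space $\cK$ has real dimension two and consists of forms with values in $L_0$. The map $(\xi,\eta)\mapsto D\xi+\eta$ is an isomorphism $\Omega^0(C;V)\oplus\cK\to\Omega^{0,1}(C;V)$.
\end{lemma}

\begin{proof}
Stokes' formula gives
$$
\int_C\big(\tfrac12\varpi(\nabla\xi\wedge\nabla\xi)+\Theta(\xi)\,dA\big)=0.
$$
If $D\xi=0$, both terms are non-negative, so $\xi=0$. By Riemann--Roch, the cokernel of $D$ has real dimension two on $L_0$ and vanishes on $L_1$.

The pairing $-\int\varpi(\alpha\wedge\eta)$ is an inner product on $(0,1)$-forms. It vanishes when $\alpha$ has type $(1,0)$ and $\eta$ has type $(0,1)$. Hence
$$
-\int\varpi(D\xi\wedge\eta)=-\int\varpi(\nabla\xi\wedge\eta)=\int\varpi(\xi,d_\nabla\eta).
$$
So $\cK$ is the orthogonal complement of the image of $D$.
\end{proof}

\subsection{Coupling forms}
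Regard $\xi$ as the tautological section over the total space $V$. For $\eta\in\cK$ and $\beta\in\Omega^1(C)$, put
$$
\lambda_{\eta,\beta}=\tfrac12\varpi(\xi,\nabla\xi)+\varpi(\xi,\eta)+\beta,\qquad\vartheta=\nabla\xi+\eta.
$$
We suppress pullbacks by $\pi$. Using $d_\nabla\eta=0$, we compute
\begin{equation}\label{eq:coupling}
d\lambda_{\eta,\beta}=\tfrac12\varpi(\vartheta\wedge\vartheta)+R\,dA,\qquad R=\Theta(\xi)+\varrho,\qquad\varrho=|\eta|^2+\frac{d\beta}{dA}.
\end{equation}
Let $J_\eta$ be the almost complex structure on $V$ which is the given one on the fibres, and is lifted from $C$ on the horizontal distribution $\ker\vartheta$. By \eqref{eq:coupling}, $d\lambda_{\eta,\beta}$ is symplectic and compatible with $J_\eta$ wherever $R>0$. A section $\xi$ is $J_\eta$-holomorphic exactly when
\begin{equation}\label{eq:holo}
D\xi+\eta=0.
\end{equation}

The next lemma will allow us to embed arbitrarily large pieces of $V$ into $X$.

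\begin{lemma}\label{lem:contract}
One can choose the connections, an element $\eta_*\in\cK$ with $\|\eta_*\|=1$, and a form $\beta_*$, so that $\varrho>0$ and the following holds for $\lambda_*=\lambda_{\eta_*,\beta_*}$. There is a compact submanifold $W\subset V$ such that the backward Liouville flow of $\lambda_*$ eventually takes any compact set into any given neighbourhood of $W$. If $g=0$, then $W$ is the zero section and is isotropic. If $g\ge2$, then $W$ is a closed disc bundle in $L_0$ and is symplectic.
\end{lemma}

\begin{proof}
Let $Z$ be the Liouville field and $v=\pi_*Z$. We have $\lambda_*=\frac12\varpi(\xi,\vartheta)+\frac12\varpi(\xi,\eta_*)+\beta_*$, so \eqref{eq:coupling} gives
\begin{equation}\label{eq:Z}
\nabla_Z\xi=\tfrac12\xi-\eta_*(v),\qquad|v|\le\frac{\frac12|\xi_0||\eta_*|+|\beta_*|}{R}.
\end{equation}

Suppose $g=0$. The conjugate of $\eta_*$ is a holomorphic section of the degree zero bundle $K_C\otimes L_0^{-1}$, so it has no zeros. Take $\beta_*=0$; then $\lambda_*$ vanishes on the zero section. The connection is unitary, and \eqref{eq:Z} implies
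$$
Z|\xi|^2\ge\big(1-|\eta_*|^2/R\big)|\xi|^2>0\qquad\text{for }\xi\ne0.
$$
This proves the claim.

Suppose $g\ge2$. Fix the connection on $L_1$, and let $b_1>0$ bound the operator norm of its non-unitary part. Put $\epsilon=1/(8b_1)$. Choose the connection on $L_0$ as in Lemma~\ref{lem:positive}, with $(8M)^{-1/2}\le\epsilon$, and choose any $\eta_*$ of norm one.

The conjugate of $\eta_*$ solves a real Cauchy--Riemann equation, so it has finitely many zeros by the similarity principle. Choose a 1-form $\beta_1$ which vanishes at these points and has $d\beta_1>0$ there. On a neighbourhood of them, $|\beta_1|\le\epsilon\,d\beta_1/dA$. Outside this neighbourhood, $|\eta_*|$ is bounded away from zero. Hence a sufficiently small positive multiple $\beta_*$ of $\beta_1$ satisfies
$$
\varrho>0,\qquad\varrho\ge\tfrac12|\eta_*|^2,\qquad|\beta_*|\le\epsilon\varrho.
$$
Now $R\ge M|\xi_0|^2+\varrho\ge\sqrt{2M}\,|\xi_0||\eta_*|$, so \eqref{eq:Z} gives $|v|\le2\epsilon$. Since $\eta_*$ takes values in $L_0$,
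$$
Z|\xi'|^2\ge(1-2b_1|v|)|\xi'|^2\ge\tfrac12|\xi'|^2.
$$
Moreover, $|v|=O(|\xi_0|^{-1})$ uniformly in $\xi'$. Therefore $Z|\xi_0|^2\ge|\xi_0|^2-O(|\xi_0|)$, which is at least $\frac12|\xi_0|^2$ when $|\xi_0|\ge r_0$, for some $r_0$. Take $W=\{\xi'=0,\ |\xi_0|\le r_0\}$. It is symplectic by \eqref{eq:coupling}.
\end{proof}

\subsection{A disc of forms}
Fix the choices of Lemma~\ref{lem:contract}, and let $\D\subset\cK$ be the closed unit disc, with some orientation. Choose forms $\beta_\eta$, depending smoothly on $\eta\in\D$, such that
$$
\beta_0=0,\qquad\beta_{\eta_*}=\beta_*,\qquad|\eta|^2dA+d\beta_\eta>0\quad\text{for }\eta\ne0.
$$
To obtain them, start with the coexact primitive of $(\|\eta\|^2-|\eta|^2)\,dA$. Near $\eta_*$, interpolate between it and $\beta_*$; the positivity condition is open and convex. Write $\lambda_\eta=\lambda_{\eta,\beta_\eta}$.

Let $\chi$ be a cutoff function which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\ell>0$, put
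$$
\Omega_\eta=d\big(\lambda_*+\chi(|\xi|/\ell)(\lambda_\eta-\lambda_*)\big).
$$

\begin{lemma}\label{lem:disc}
For large $\ell$, the form $\Omega_\eta$ is non-degenerate except when $\eta=0$ and $\xi=0$. We have $\Omega_{\eta_*}=d\lambda_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:coupling}, only the region $\ell\le|\xi|\le2\ell$ needs checking. Rescale it to $1\le|\xi|\le2$ and divide the forms by $\ell^2$. As $\ell\to\infty$, the primitives converge in $C^1$ to $\lambda_0=\frac12\varpi(\xi,\nabla\xi)$, uniformly in $\eta$. The form $d\lambda_0$ is non-degenerate on this region.
\end{proof}

Fix such an $\ell$, and let $U=\{|\xi|\le3\ell\}\subset V$.

\section{Constructing the twists}\label{sec:twists}

\subsection{Embedding the local model}
We use two forms of Gromov's $h$-principle; see \cite[Section~3.4.2]{Gr} and \cite[Theorem~12.1.1 and Chapter~14]{EM}.

\begin{theorem}[Gromov]\label{th:gromov}
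Let $(X',\omega)$ be a symplectic manifold.
\begin{enumerate}
\item Let $(W,\omega_W)$ be a compact symplectic manifold, possibly with boundary, and suppose $\dim W\le\dim X'-4$. Consider an embedding $W\to X'$ which pulls $[\omega]$ back to $[\omega_W]$, and whose differential is homotopic through injective bundle maps to a symplectic one. It is isotopic to an embedding which pulls $\omega$ back to $\omega_W$.
\item Suppose $\dim X'\ge6$. Consider a map from a closed surface to $X'$ which pulls $[\omega]$ back to zero, and is covered by an injective bundle map with isotropic image. It is homotopic to an isotropic embedding.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:embed}
Let $A\in H_2^\omega$ satisfy \eqref{eq:index}. Let $X'\subset X$ be the complement of finitely many disjoint closed tubular neighbourhoods of surfaces. For some $c>0$, there is a symplectic embedding $(U,c\,d\lambda_*)\to(X',\omega)$ taking $[C]$ to $A$.
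\end{lemma}

\begin{proof}
The class $A$ is spherical, so it is represented by a map $\phi\colon C\to X$. By general position we may assume that its image lies in $X'$. Symplectic vector bundles over $C$ are classified by their rank and Chern number. Hence \eqref{eq:index} and \eqref{eq:c1V} give a symplectic isomorphism $TV\cong(\phi\circ\pi)^*TX$.

Let $W$ be as in Lemma~\ref{lem:contract}. If $g=0$, Theorem~\ref{th:gromov}(2) gives an isotropic embedding $W\to X'$ in class $A$.

If $g\ge2$, then $n\ge4$ and $W$ has dimension four; enlarge it slightly in $L_0$. Our isomorphism restricts to a symplectic injection $TW\to(\phi\circ\pi)^*TX$. By Hirsch's theorem, this is homotopic to the differential of an immersion. A generic immersion is an embedding near $C$, and shrinking the fibres of $W$ gives an embedding of all of $W$. Since $\omega(A)=0$, Theorem~\ref{th:gromov}(1) makes the embedding symplectic.

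In either case, the symplectic normal bundles of $W$ in $V$ and in $X$ have equal Chern numbers, so they are isomorphic. By the isotropic or symplectic neighbourhood theorem, a neighbourhood of $W$ in $(V,d\lambda_*)$ embeds symplectically in $X'$. By Lemma~\ref{lem:contract}, the Liouville flow for a large negative time takes $U$ into this neighbourhood. This flow multiplies $d\lambda_*$ by a positive constant.
\end{proof}

Identify $U$ with its image. Let $\omega_\eta$ be the closed form on $X$ which equals $c\,\Omega_\eta$ on $U$ and $\omega$ elsewhere. These forms are cohomologous to $\omega$, and $\omega_{\eta_*}=\omega$. They are symplectic for $\eta\ne0$.

\begin{definition}[Twist]\label{def:twist}
Apply Moser's argument to the loop $\omega_\eta$, $\eta\in\bd\D$, based at $\eta_*$, using primitives supported in $U$. The endpoint of the resulting isotopy is a symplectomorphism $f_A$ of $(X,\omega)$, called a \emph{twist} in class $A$.
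\end{definition}

By construction, $f_A$ is supported in $U$ and is smoothly isotopic to the identity. We will not need to know how it depends on the choices.

\subsection{Fibrations from relations}\label{subsec:relation}
Let $A_1,A_2,\ldots\in H_2^\omega$ satisfy \eqref{eq:index} for the same $g$, and be pairwise distinct modulo torsion. Suppose there is a closed 2-form $\sigma$ with $\sigma(A_i)>0$ for all $i$. By Lemma~\ref{lem:embed} and induction, we can choose twists $f_i=f_{A_i}$ supported in pairwise disjoint copies $U_i$ of $U$. They commute. Let $C_i\subset U_i$ be the zero sections.

Let $m=(m_i)$ be a finitely supported sequence of integers such that $\prod f_i^{m_i}$ is symplectically isotopic to the identity. Form the boundary connected sum of $|m_i|$ copies of the $i$-th disc of forms, for all $i$, reversing their orientations if $m_i<0$. This is a family of forms on $X$ parametrised by a disc.

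Let $\omega^s$ be its boundary loop, and let $\phi_s$ be the Moser isotopy, so that $\phi_s^*\omega^s=\omega$ and $\phi_1=\prod f_i^{m_i}$. Choose a symplectic isotopy $\psi_s$ from the identity to $\phi_1$. Then $\phi_s\psi_s^{-1}$ is a loop of diffeomorphisms pulling $\omega^s$ back to $\omega$. Use it to attach a second disc carrying the constant family $(X,\omega)$.

We obtain a smooth bundle $E_m\to S^2$ with closed forms $\omega_y$ on its fibres, all in the class $[\omega]$. They are symplectic except at finitely many \emph{special points} $y$. There are $|m_i|$ special points of type $i$, and at each of them the form degenerates exactly along $C_i$.

Choose almost complex structures $J_y$ on the fibres which equal the model structures $J_\eta$ near the degenerate loci, and are tamed by $\omega_y$ away from these loci. Choose closed forms $\sigma_y$ on the fibres, in the class $[\sigma]$, equal to $\sigma$ on the base fibre. We require that $\sigma_y=\sigma(A_i)\,dA$ on $U_i$, for $y$ near a special point of type $i$. This is possible because $U_i$ retracts to $C_i$.

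For all small $\tau>0$, the form $\omega_y+\tau\sigma_y$ tames $J_y$ for every $y$. Near the degenerate loci this follows from \eqref{eq:coupling}, and elsewhere from compactness. Thus $E_m$ is a fibration, in the sense of Section~\ref{sec:finite}, with fibre $(X,\omega+\tau\sigma)$.

Also, $\omega_y$ is non-negative on complex lines, and positive on them away from the degenerate loci. This has the following consequence.

\begin{lemma}\label{lem:zero}
If a non-constant $J_y$-holomorphic curve has zero $\omega$-area, then $y$ is a special point, of type $i$ say, and all non-constant components of the curve map to $C_i$.\qed
\end{lemma}

\section{Proofs of the theorems about smoothly trivial symplectomorphisms}

\subsection{Counting the curves of zero area}
Put $d=g/2+1$. When $g\ge2$, we take the curve $C$ of Section~\ref{sec:local} to be general, in the following sense:
\begin{enumerate}
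\item $C$ has gonality $d$;
\item up to automorphisms of $\P^1$, there are finitely many maps $C\to\P^1$ of degree $d$, and each has $3g$ distinct simple branch points;
\item at each of these maps, the Hurwitz space maps locally isomorphically to the deformation space of $C$.
\end{enumerate}
These are classical properties of a general curve of even genus. Indeed, every curve has a map to $\P^1$ of degree at most $d$, by the Brill--Noether existence theorem \cite[Chapter~V]{ACGH}. Simply branched covers of degree $d$ depend on $3g-3$ parameters, while all other covers of degree at most $d$ depend on fewer. Generic smoothness then gives (2) and (3).

\begin{proposition}\label{prop:count}
There are non-zero rational numbers $\nu_i$, independent of $m$, such that
$$
n_{E_m}(A_i,3g)=\nu_i\,m_i.
$$
\end{proposition}

\begin{proof}
Consider a stable map contributing to this invariant. It consists of an admissible cover $\Sigma\to T$, simply branched at the $3g$ marked points, and a $J_y$-holomorphic map from $\Sigma$ to a fibre. By Lemma~\ref{lem:zero}, $y$ is special, of some type $j$, and the non-constant components map to $C_j$.

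If $g=0$, then $d=1$ and $A_i=kA_j$ modulo torsion, for some $k\ge1$. Both classes have Chern number $2-n\ne0$, so $k=1$ and $j=i$. The stable map is an isomorphism onto $C_i$.

Suppose $g\ge2$, and let $\Sigma'$ be a non-constant component. It covers $C_j$, so its gonality is at least $d$. Therefore $\Sigma'$ is the entire preimage of a component $T_0$ of $T$. It follows that $\Sigma$ is connected, and its arithmetic genus is $g$ by Riemann--Hurwitz. Hence $\Sigma'\to C_j$ is an isomorphism, and all other components of $\Sigma$ are rational and are contracted. In particular, $j=i$.

By (2), the map $\Sigma'\to T_0$ has $3g$ distinct branch points. Each is a marked point or a node of $T$. By stability, a tree attached to $T_0$ at a node carries at least two marked points. There are only $3g$ marked points, so $T=T_0$. Thus, at each special point of type $i$, the moduli space consists of the finitely many degree $d$ covers $C_i\to\P^1$, with all orderings of their branch points.

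It remains to check regularity. Consider first $C_i$ as a genus $g$ curve in the family $J_y$. By \eqref{eq:holo}, the normal part of its parametrised linearised operator is $(\xi,\eta)\mapsto D\xi+\eta$. This is an isomorphism by Lemma~\ref{lem:coker}. So the curve is regular and isolated in the family. Its sign depends only on $i$ and on the orientation of the parameter disc, and changes when that orientation is reversed.

For the orbifold map to $\cE$, the direction of the base $S^2$ contributes the parameter $y$ and no obstruction, since $T$ is rational. The remaining deformation problem is the one just considered, with the deformations of $C_i$ replaced by those of the cover. By (3), these two spaces are identified by a complex linear isomorphism. Hence all the orbifold maps at a given special point are regular and have the same sign. Their total weight is a non-zero number $\pm\nu_i$, where the sign is that of $m_i$. Summing over the $|m_i|$ special points proves the formula.
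\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first choose the genus. If $n=3$, then $N=1$, and we take $g=0$. If $n\ge4$ and $N=0$, then $n=4$, and we take $g=2$. In the remaining case, the congruence
$$
(n-3)(g-1)\equiv1\pmod N
$$
has an even solution $g\ge2$. Indeed, it is solvable because $\gcd(N,n-3)=1$. For even $N$ every solution is even, and for odd $N$ we can change the parity by adding $N$.

In all cases there is $A_0\in H_2^\omega$ satisfying \eqref{eq:index}. Choose a closed form $\sigma$ with $\sigma(B)>0$. After adding a multiple of $B$ to $A_0$, the classes $A_i=A_0+iB$, $i\ge1$, satisfy the assumptions of Subsection~\ref{subsec:relation}. The commuting twists $f_i$ define a homomorphism
$$
\bigoplus_{i\ge1}\Z\longrightarrow K(X,\omega).
$$

Take finitely many linearly independent elements $m$ of its kernel. For sufficiently small $\tau$, the corresponding $E_m$ are all fibrations with the same fibre $(X,\omega+\tau\sigma)$. By Proposition~\ref{prop:count}, the functions $n_{E_m}$ are linearly independent. Apply Theorem~\ref{th:finite} with $d=g/2+1$. The number of elements $m$ is at most $(b_2(X)+3)h^2$, and this bound does not depend on $\tau$.

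So the kernel has finite rank, and is therefore supported on finitely many indices. The remaining twists freely generate a free abelian subgroup of $K(X,\omega)$ of infinite rank.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eight}]
The rational classes $[\omega]$ and $c_1(X)$ span a proper subspace of $H^2(X;\mathbb Q)$, so they vanish on a common non-torsion class. As $n-3=1$, Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Choose a basis $x_1,\dots,x_r$ of $H^2(X;\Z)$ with $c_1(X)=N_0x_1$. Since $r\ge3$, the positive real multiples of the integral classes $a=\sum a_ix_i$ with $\gcd(a_2,\dots,a_r)=1$ are dense in $H^2(X;\R)$. Perturb $\omega$ to a form $\omega'$ whose class is such a multiple. The pair $x_1,a$ extends to a basis of $H^2(X;\Z)$. Hence $N=N_0$ for $\omega'$, and there is a non-torsion class on which both $\omega'$ and $c_1$ vanish. Now apply Theorem~\ref{th:main}.
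\end{proof}

\end{document}
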